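\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{times}
\DeclareMathOperator{\EX}{\mathbb{E}}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Ball}{Ball}
\newcommand{\OPT}{\mathrm{OPT}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\title{Short Ballots for Strings:\\ Subexponential Approximation Schemes for Median String, Center String and Multiple Alignment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider three classical ways to aggregate strings under edit distance: the median string, the center string, and sum-of-pairs multiple sequence alignment. Each has a simple $2$-approximation, and no better constant was known even in time $2^{N^{o(1)}}$, where $N$ is the input size. For every fixed $\varepsilon>0$ we give deterministic $(1+\varepsilon)$-approximations for all three in time $2^{N^{o(1)}}$, for any number of strings and any alphabet. Hence, under the Exponential Time Hypothesis, none of these problems is APX-hard, and none is NP-hard to approximate within any constant above $1$. The reason is that, up to a small error in their distances, the input strings can tell apart only $2^{d^{o(1)}\log^2N}$ of the strings in a ball of radius $d$. We prove this by a recursion in which a few extra samples at each level control a high moment of the error. It also follows that the exact median of $N^{o(1)}$ randomly chosen inputs is nearly optimal for the whole input.
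\end{abstract}

\section{Introduction}
Many tasks in computational biology and data analysis call for a single summary of a collection of strings. This is a metric social choice problem. The voters are strings $x_1,\dots,x_n$, every string is an alternative, and disutility is edit distance. A \emph{median string} minimizes the average disutility, and a \emph{center string} minimizes the maximum. The related \emph{multiple alignment} problem asks us to insert gaps into the inputs so as to minimize the number of mismatches summed over all pairs.

All three problems are NP-hard \cite{HC00,NR05,Eli06}. Building the solution around the best single input gives a $2$-approximation \cite{Gus93}, and this constant has stood for more than thirty years. Jiang, Kearney and Li \cite{JKL99} asked whether multiple alignment with metric scores has a polynomial-time approximation scheme. Chakraborty, Das and Krauthgamer \cite{CDK21} asked whether the factor $2$ can be beaten for the median. The usual route to a negative answer is APX-hardness, which is known for non-metric scores \cite{WJ94,Jus01} and for medians and centers of permutations \cite{ACC26}. Whether the edit distance problems are APX-hard has, as far as we know, remained open.

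We show that they are not, assuming the Exponential Time Hypothesis (ETH) \cite{IP01}. We do so by computing a ballot of subexponential length that contains a nearly optimal alternative.

Our starting point is an idea of Fain, Fan and Munagala \cite{FFM20} from randomized voting. They showed that an order statistic of $O(k)$ samples turns a bound on the mean into a bound on the $k^{th}$ moment, whatever the numbers of voters and alternatives. We apply this inside the dynamic program for edit distance. We arrange that only $P=\mathrm{polylog}(d)$ table entries compete at each step, where $d$ is the distance scale. A bound on the moment of order $\log P$ then lets us take the best of them while keeping the mean squared error under control. The overhead per step is a power of $\log\log d$ and does not depend on the input size, so we can afford it at every level of a deep recursion.

\subsection{Summary of Results}
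Let $N$ be the input size, and let $\OPT$ be the optimal average distance, radius, or average pairwise cost, as appropriate. Always $\OPT=O(N)$. Throughout, $\kappa(d)$ stands for a nondecreasing function, at least $1$, of the form
$$\kappa(d)=d^{\,O(\log\log\log d/\log\log d)}=d^{o(1)}\qquad(d\to\infty).$$
The absolute constant in the exponent may differ between statements.

Our main result (Theorem~\ref{thm:main}) is a deterministic $(1+\varepsilon)$-approximation for each problem in time $2^{O_\varepsilon(\kappa(\OPT)\log^2N)}$. Table~\ref{tab} compares it with earlier work. It rests on a bound on the number of distinguishable alternatives (Theorem~\ref{thm:pack}). The same bound shows that $O_\varepsilon(\kappa(\OPT)\log^2N)$ random voters can find a near-optimal median by themselves (Theorem~\ref{thm:sample}).

\begin{table}[htbp]
\centering
\begin{tabular}{||c|c|c||}
\hline
Problem & Previous ratio & This paper\\ \hline
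Median string & $2-o(1)$ (folklore, see \cite{CDK21}) & $1+\varepsilon$ (Thms.~\ref{thm:main}, \ref{thm:sample})\\ \hline
Center string & $2$ (folklore) & $1+\varepsilon$ (Thm.~\ref{thm:main})\\ \hline
Multiple alignment & $2-o(1)$ \cite{Gus93,BLP97} & $1+\varepsilon$ (Thm.~\ref{thm:main})\\ \hline
\end{tabular}
\caption{Best worst-case ratios known to us in time $2^{N^{o(1)}}$, for unit costs.}
\label{tab}
\end{table}

Our running times are not polynomial. We settle the question of APX-hardness under ETH, and we do not decide here what ratio polynomial time allows.

\subsection{Related Work}
\subsubsection{Aggregating Strings.}
For $n$ strings of length $L$, dynamic programming finds a median or an optimal alignment in time $L^{O(n)}$ \cite{San75}. Bafna, Lawler and Pevzner \cite{BLP97} obtain ratio $2-l/n$ for multiple alignment, for any fixed $l$. Li, Ma and Wang \cite{LMW00} give approximation schemes when alignments are confined to a band of constant width. The factor $2$ can be beaten for medians of prescribed length when the average distance is $\Omega(L)$, and for medians of permutations in the Ulam metric \cite{CDK21}. The Ulam median and center are NP-hard to approximate within $35/34-\varepsilon$ \cite{ACC26}. There the output must be a permutation, and our theorem shows that under ETH no such hardness holds for unrestricted strings.

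\subsubsection{Estimating the Distance Between Two Strings.}
Sampling a tree of substrings of one string, with full access to the other, is due to Andoni, Krauthgamer and Onak \cite{AKO10}, who obtained polylogarithmic factors. Mao and Rubinstein \cite{MR26} reach $1+\varepsilon$ in slightly subquadratic time, using the fact that an alignment is nearly straight at most scales. We use both ideas. Improving a recursive estimate over many rounds appears in the work of Saks and Seshadhri \cite{SS10}. A recent preprint \cite{Ope26} gives an almost-linear-time approximation scheme for two strings. We use no result from it, but its methods may overlap with Section~\ref{sec:tables}, and we claim no priority for that two-string machinery. A fast algorithm for two strings does not by itself help with our problems, whose difficulty is the number of alternatives.

\subsubsection{Sampling and Learning.}
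The moment bound of \cite{FFM20} is a form of the classical median trick. We combine it with randomized multilevel Monte Carlo \cite{RG15}, truncated as in \cite{ACJ21}. Our soft minimum is Vovk's aggregating algorithm \cite{Vov90}, run separately at each state as in \cite{EKM09}. The reduction from alignments to profiles uses the sample-mean argument of \cite{IKI94}.

\section{Preliminaries}
The input consists of strings $x_1,\dots,x_n$, and $N=n+\sum_i|x_i|$. We write $\ed$ for unit-cost edit distance. We may take the alphabet $\Sigma$ to be the nonempty set of letters that occur, since other letters never help. Logarithms are to base $2$.

\subsection{Three Objectives}
The median problem minimizes $SC(y)=\frac1n\sum_i\ed(x_i,y)$ over $y\in\Sigma^*$. The center problem minimizes $\max_i\ed(x_i,y)$. A multiple alignment inserts gap symbols ``$-$'' into the inputs to obtain rows of equal length. Its cost is the Hamming distance between rows $i$ and $j$, averaged over all $n^2$ ordered pairs. This is the sum-of-pairs score multiplied by $2/n^2$.

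\subsection{Profiles}
To treat the three problems together, we enlarge the set of alternatives. A \emph{column} is a probability distribution on $\Sigma\cup\{-\}$. Let $\Gamma$ be a finite set of columns that contains the point mass $e_a$ for each $a\in\Sigma$. We identify $e_a$ with $a$. A \emph{profile} is a string $y\in\Gamma^*$.

For $x\in\Sigma^*$, let $\cost(x,y)$ be the least cost of an order-preserving partial matching between the letters of $x$ and the columns of $y$. Matching $a$ with $\mu$ costs $\frac12\|e_a-\mu\|_2^2$, an unmatched column $\mu$ costs $\frac12\|e_--\mu\|_2^2$, and an unmatched letter costs $1$. If $y\in\Sigma^*$ then $\cost(x,y)=\ed(x,y)$. All these elementary costs lie in $[0,1]$, so one edit changes the total by at most $1$. With $\ed(y,y')$ taken over the alphabet $\Gamma$, we have
\begin{align}
|\cost(x,y)-\cost(x',y')|&\le\ed(x,x')+\ed(y,y'),\label{eq:lip}\\
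\cost(x,yy')&=\min_{x=uu'}\big(\cost(u,y)+\cost(u',y')\big).\label{eq:cat}
\end{align}
For $z\in\Sigma^*$, let $\Ball(z,d)=\{y\in\Gamma^*:\ed(z,y)\le d\}$.

\begin{definition}
Profiles $y,y'$ are \textbf{$(\theta,d)$-similar} on a set $X\subseteq\Sigma^*$ if, for every $x\in X$, the numbers $\cost(x,y)+d$ and $\cost(x,y')+d$ are within a factor $1+\theta$ of each other.
\end{definition}

\section{Counting Distinguishable Alternatives}
A ball of radius $d$ can contain $2^{\Omega(d)}$ profiles. This section shows that a given electorate sees far fewer.

\begin{theorem}\label{thm:pack}
There is an absolute constant $d_0$ for which the following holds. Let $d\ge d_0$ and $\theta\ge88(\log d)^{-1/24}$. Let $z\in\Sigma^*$, and let $X\subseteq\Sigma^*$ be finite and nonempty. If no two members of $Y\subseteq\Ball(z,d)$ are $(\theta,d)$-similar on $X$, then
$$\log|Y|\le\kappa(d)\cdot\log(2|X|)\cdot\log\big((|z|+2)|\Gamma|\big).$$
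\end{theorem}

We will inspect a small random part of a description of $y$, and from it estimate $\cost(x,y)$ for all $x\in X$ at once. The estimator serves only for counting, so its running time does not matter.

Fix $z$ and $X$, and set
$$M=\lceil(\log d)^{1/24}\rceil,\qquad h=\lceil\log_Md\rceil .$$
Then $h\le M^{24}$ and $d\le M^h\le Md$. By the choice of $d_0$, we may assume that $M$ exceeds any given absolute constant.

An \emph{instance} is a factorization $z=z_1\cdots z_{M^h}$, with empty pieces allowed, together with profiles $y_i$ such that $\ed(z_i,y_i)\le1$. Every $y\in\Ball(z,d)$ equals $y_1\cdots y_{M^h}$ for some instance. Place the pieces at the leaves of a complete $M$-ary tree of height $h$. For a node $v$, let $z_v$ and $y_v$ be the concatenations of the pieces below it, and let $v_1,\dots,v_M$ be its children.

The \emph{record} of an internal node $v$ lists the positions in $z$ at which $z_{v_1},\dots,z_{v_M}$ begin and end. The record of a leaf gives its two end positions and its edit. A record thus has $O(M\log((|z|+2)|\Gamma|))$ bits.

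\subsection{Samplers and Higher Moments}
A \emph{table} $F$ assigns a real number $F(\iota)$ to each instance and each index $\iota$ in some fixed index set. We leave the instance out of the notation.

\begin{definition}
A \textbf{probe} chooses a set of nodes using only its random coins, reads their records, and outputs an estimate for every index. Its \textbf{price} is the expected number of records read. A \textbf{sampler} for $F$ is a probe whose estimate has mean $F(\iota)$ and variance at most $1$, for every instance and every $\iota$.
\end{definition}

We begin with the moment bound and its consequence for samplers.

\begin{lemma}[{\cite[Lemma 2]{FFM20}}]\label{lem:ffm}
If $Z$ is the median of $2k-1$ i.i.d.\ nonnegative random variables with mean $\mu$, then $\EX[Z^k]\le(4\mu)^k$.
\end{lemma}
\begin{proof}
$Z^k$ is at most the product of the $k$ largest variables, and hence at most the sum of the products over all $k$-subsets. There are at most $4^k$ subsets, and each product has mean $\mu^k$.
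\end{proof}

\begin{lemma}\label{lem:max}
Suppose $F$ has a sampler of price $C$. For $P\ge2$ and $0<\xi\le10$ there is a probe of price $O(C\xi^{-2}\log P)$ whose estimates $\widehat F$ satisfy
$$\EX\max_{\iota\in I}|\widehat F(\iota)-F(\iota)|^2\le\xi^2$$
for every instance and every set $I$ of at most $P$ indices.
\end{lemma}
\begin{proof}
The average of $\lceil8/\xi^2\rceil$ independent runs has mean squared error at most $\xi^2/8$. Let $k=\lceil\log P\rceil$, and output at each index the median of $2k-1$ independent averages. The squared error of the median is at most the median of the squared errors. By Lemma~\ref{lem:ffm}, its $k^{th}$ moment is at most $(\xi^2/2)^k$. By Jensen's inequality, the expected maximum over $I$ is at most $(P(\xi^2/2)^k)^{1/k}\le\xi^2$.
\end{proof}

Call a table \emph{anchored} at $v$ if the record of $v$ and the index determine a \emph{baseline} that is within $10$ of the entry. Call $F$ \emph{$P$-local} at $v$ over tables $F_1,\dots,F_r$, with constants $L_1,\dots,L_r>0$, if the following holds. For each index $\iota$ and each value of the record of $v$, there are index sets $I_1,\dots,I_r$ of size at most $P$ such that any two instances with this record satisfy
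\begin{equation}\label{eq:local}
|F(\iota)-F'(\iota)|\le\sum_{i=1}^rL_i\max_{\iota'\in I_i}|F_i(\iota')-F_i'(\iota')|.
\end{equation}
Here $F'$ and $F_i'$ denote the values on the second instance.

\begin{lemma}\label{lem:compose}
Let $F_1,\dots,F_r$ be anchored at $v$ and have samplers of prices $C_1,\dots,C_r$.
\begin{enumerate}
\item[(a)] If the $F_i$ have the same index set, their average has a sampler of price $O(1+\max_iC_i)$.
\item[(b)] Suppose $r\le3$ and $F$ is $P$-local at $v$ over the $F_i$, with constants $L_i$. Then some table $\widetilde F$ with $|\widetilde F-F|\le1/P$ everywhere has a sampler of price $O(\log^3P)\,(1+\sum_iL_i^2C_i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Read the record of $v$ and run the sampler of a uniformly random $F_i$. Subtract the baseline of $F_i$ and add the average baseline. The result is unbiased and has variance at most $101$. Average $101$ independent runs.

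(b) Fix the record of $v$ and an index $\iota$. By \eqref{eq:local}, $F(\iota)$ is a function of the entries indexed by $I_1,\dots,I_r$, and this function is $1$-Lipschitz for the norm $\sum_iL_i\|\cdot\|_\infty$. Extend it to a $1$-Lipschitz function $\Phi$ on all real vectors, by McShane's formula $\Phi(w)=\min_{w'}(\Phi(w')+\|w-w'\|)$, where $w'$ ranges over the vectors that arise from instances.

For $0<\xi\le1$, define a probe as follows. Read the record of $v$, and put $\xi_i=\xi/(3L_i)$. Estimate $F_i$ by its baseline if $\xi_i\ge10$, and otherwise by Lemma~\ref{lem:max} with accuracy $\xi_i$. Then apply $\Phi$. By Minkowski's inequality, the root mean squared error at each index is at most $\xi$. The price is at most $C_*/\xi^2$, where $C_*=O(\log P)(1+\sum_iL_i^2C_i)$.

Let $G_l$ denote the output for $\xi=2^{-l}$, and let $J=\lceil\log P\rceil$. Take independent bits $\chi_l$ with $\Pr[\chi_l=1]=4^{-l}$, and form
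$$G=G_0+\sum_{l=1}^J4^l\chi_l\,(G_l-G_{l-1}).$$
Each term uses fresh runs, which are made only if $\chi_l=1$. Define $\widetilde F=\EX[G]=\EX[G_J]$. This is within $2^{-J}\le1/P$ of $F$. The $l^{th}$ term has second moment at most $4^l(3\cdot2^{-l})^2=9$ and price at most $2C_*$. So $G$ has variance at most $9J+1$ and price at most $(2J+1)C_*$. The average of $9J+1$ independent copies is the required sampler.
\end{proof}

\subsection{A Nearly Linear Dynamic Program}\label{sec:tables}
By \eqref{eq:cat}, the normalized cost at a node is a minimum, over ways of splitting $x$, of an average over the children. Lemma~\ref{lem:compose} makes averages cheap, but there are too many splits to take this minimum cheaply. We therefore replace it by $T$ rounds of a soft minimum, each of which is almost an average. Set
$$T=M^{22},\qquad\beta=M^6,\qquad\eta=M^{-7},\qquad\zeta=M^{-26}.$$

\paragraph{States.} The tables below have a string $x\in X$ as part of their index, which we suppress. Extend $x$ infinitely in both directions by a fixed letter. A \emph{state} is a pair $\sigma=(p,q)\in\mathbb Z^2$. For a profile $y$, define
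$$c_y(p,q)=\begin{cases}\cost(x[p,q),y)&p\le q,\\ \cost(\emptyset,y)+p-q&p>q,\end{cases}$$
where $\emptyset$ is the empty string and $x[0,|x|)$ is the original $x$. By \eqref{eq:lip}, $c_y$ is $1$-Lipschitz in each argument. Moreover,
\begin{equation}\label{eq:sub}
c_{yy'}(p,q)\le c_y(p,r)+c_{y'}(r,q)\qquad\text{for all integers }p,q,r.
\end{equation}
For $p\le r\le q$ this is \eqref{eq:cat}. If $p\le q$ and $r\notin[p,q]$, moving $r$ one step towards $[p,q]$ lowers one term by $1$ and raises the other by at most $1$. If $p>q$, add the inequalities $c_y(p,r)\ge\cost(\emptyset,y)+p-r$ and $c_{y'}(r,q)\ge\cost(\emptyset,y')+r-q$.

For a node $v$ of height $j$, let
$$D_v(\sigma)=c_{y_v}(\sigma)/M^j,\qquad U_v(\sigma)=c_{z_v}(\sigma)/M^j+1.$$
Since $\ed(z_v,y_v)\le M^j$, we have $U_v-2\le D_v\le U_v$. The table $U_v$ is determined by the record of $v$, and also by the record of its parent.

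\paragraph{Splits.} Let $v$ have height $j\ge1$. Its \emph{grid} consists of the multiples of the integer $\max(1,\zeta M^{j-1})$. A \emph{split} of a grid state $(p,q)$ is a sequence $a=(a_0,\dots,a_M)$ of grid points with $a_0=p$ and $a_M=q$. With $\lambda_b=|z_{v_1}|+\dots+|z_{v_b}|$, its \emph{deviation} is
$$\max_b\Big|a_b-p-\lambda_b-\frac bM(q-p-\lambda_M)\Big|.$$
The split is \emph{admissible} if its deviation is at most $M^{j+2}$, and \emph{narrow} if its deviation is at most $2\eta M^{j-1}$. Both notions depend on the instance only through the record of $v$. Admissible splits always exist. Each $a_b$ takes at most $3M^{29}$ values among them, so there are at most $e^{M^2}$ of them.

\paragraph{The recursion.} We define tables $V^t_v$ for $0\le t\le T$. Put $V_v^0=U_v$ at every node, and $V_v^t=D_v$ for $t\ge1$ at the leaves. For an internal node $v$ of height $j$, a grid state $\sigma$ and a split $a$ of $\sigma$, let
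$$Q^t(a)=\frac1M\sum_{b=1}^MV^t_{v_b}(a_{b-1},a_b),\qquad H^t(a)=\sum_{\tau=1}^{t-1}Q^\tau(a).$$
For a function $H$ on the narrow splits of $\sigma$, write $f(H)=-\beta^{-1}\ln\sum_ae^{-\beta H(a)}$. For $t\ge1$ put
\begin{align*}
A^t(\sigma)&=\min_{a\text{ admissible}}Q^{t-1}(a),\\
S^t(\sigma)&=f(H^t+Q^t)-f(H^t),\\
R^t(\sigma)&=\min\{U_v(\sigma),A^t(\sigma),S^t(\sigma)\},
\end{align*}
omitting $S^t$ if $\sigma$ has no narrow split. If $\pi^t$ is the distribution on narrow splits proportional to $e^{-\beta H^t}$, then
\begin{equation}\label{eq:soft}
S^t(\sigma)=-\beta^{-1}\ln\sum_a\pi^t(a)e^{-\beta Q^t(a)}\ \ge\ \min_aQ^t(a).
\end{equation}
Finally, for an arbitrary state $\sigma$, let
\begin{equation}\label{eq:env}
\overline V^t_v(\sigma)=\min_{\text{grid states }\sigma'}\Big(R^t(\sigma')+\frac{2\|\sigma-\sigma'\|_1}{M^j}\Big).
\end{equation}
We call the tables \emph{valid} if $|V_v^t-\overline V_v^t|\le\zeta$ everywhere, for all internal $v$ and all $t\ge1$. This slack will absorb the bias in Lemma~\ref{lem:compose}.

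\begin{lemma}\label{lem:basic}
Suppose the tables at and below a node $v$ of height $j$ are valid. Then for all $t,\sigma,\sigma'$,
\begin{gather*}
U_v(\sigma)-3\le D_v(\sigma)-j\zeta\le V_v^t(\sigma)\le U_v(\sigma)+2,\\
|V_v^t(\sigma)-V_v^t(\sigma')|\le2\|\sigma-\sigma'\|_1/M^j+2\zeta.
\end{gather*}
\end{lemma}
\begin{proof}
The first inequality holds because $h\zeta\le M^{-2}$. The others are clear for leaves and for $t=0$. In the remaining cases, induction and \eqref{eq:sub} give $Q^\tau(a)\ge D_v(\sigma')-(j-1)\zeta$ for every $\tau$ and every split $a$ of a grid state $\sigma'$. With \eqref{eq:soft}, this yields
\begin{equation}\label{eq:Rlow}
R^t(\sigma')\ge D_v(\sigma')-(j-1)\zeta.
\end{equation}
Since $D_v$ is $M^{-j}$-Lipschitz, $\overline V_v^t\ge D_v-(j-1)\zeta$ at every state. Taking the nearest grid state in \eqref{eq:env} gives $\overline V^t_v\le U_v+1$. Also, \eqref{eq:env} is $2M^{-j}$-Lipschitz in $\sigma$. Validity now gives the claims.
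\end{proof}

The next two lemmas show that valid tables are accurate on average over the rounds, and that some valid tables have cheap samplers. At the root $o$, define
$$\Psi(x)=\frac1T\sum_{t=1}^TV_o^t(0,|x|).$$

\begin{lemma}\label{lem:accurate}
For valid tables, every instance and every $x\in X$ satisfy
$$|M^h\Psi(x)-\cost(x,y_o)|\le\frac{21}M\big(\cost(x,y_o)+d\big).$$
\end{lemma}
\begin{proof}
Lemma~\ref{lem:basic} gives $M^h\Psi(x)\ge\cost(x,y_o)-M^{h-2}\ge\cost(x,y_o)-d/M$. It remains to prove the upper bound.

By \eqref{eq:cat}, we can cut $x$ into pieces, one for each leaf, whose costs sum to $\cost(x,y_o)$. Let $x_v$ be the concatenation of the pieces below $v$, and let $\sigma_v$ be its pair of end positions. For $v$ of height $j$, define
$$\delta_v=D_v(\sigma_v),\qquad m_v=\frac{|x_v|-|z_v|}{M^j},\qquad e_v=\sum_{t=1}^T\big(V_v^t(\sigma_v)-\delta_v\big).$$
Both $\delta_v$ and $m_v$ equal the averages of their values at the children. For $\delta_v$ this follows from \eqref{eq:cat} and the optimality of the cuts. We also have $|m_v|\le\ed(x_v,z_v)/M^j\le\delta_v+1$. At a leaf $e_v=0$, and at every node $e_v\le4T$ by Lemma~\ref{lem:basic}.

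Call $v$ \emph{heavy} if $\delta_v>M$. For an internal node $v$, let $s_v^2=\frac1M\sum_b(m_{v_b}-m_v)^2$. We claim that if $v$ is internal and not heavy, then
\begin{equation}\label{eq:step}
e_v\le\frac1M\sum_be_{v_b}+8\zeta T+M^{-4}+3M^{16}s_v^2.
\end{equation}

The end positions of $x_{v_1},\dots,x_{v_M}$ form a sequence whose deviation is
$$M^{j-1}\max_b\Big|\sum_{i\le b}(m_{v_i}-m_v)\Big|\le M^j\min\{s_v,\,2(M+1)\}.$$
Round each position to the grid. Each moves by at most $\zeta M^{j-1}$, so the deviation changes by at most $2\zeta M^{j-1}\le\eta M^{j-1}$. We obtain an admissible split $a$ of a grid state $\sigma'$, and $a$ is narrow if $s_v\le\eta/M=M^{-8}$. By validity and Lemma~\ref{lem:basic}, for $t\ge1$,
\begin{equation}\label{eq:round}
V_v^t(\sigma_v)\le R^t(\sigma')+2\zeta,\qquad Q^t(a)\le\frac1M\sum_bV_{v_b}^t(\sigma_{v_b})+6\zeta.
\end{equation}
If $s_v\le M^{-8}$, the soft minima telescope:
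$$\sum_{t=1}^TS^t(\sigma')=f(H^{T+1})-f(0)\le\sum_{t=1}^TQ^t(a)+\frac{M^2}\beta=\sum_{t=1}^TQ^t(a)+M^{-4}.$$
If $s_v>M^{-8}$, we use $Q^0(a)-Q^T(a)\le3$ to get
$$\sum_{t=1}^TA^t(\sigma')\le\sum_{t=0}^{T-1}Q^t(a)\le\sum_{t=1}^TQ^t(a)+3M^{16}s_v^2.$$
In either case, \eqref{eq:round} gives \eqref{eq:step}.

Now walk down from the root, moving to a uniformly random child at each step, and stop at the first node that is heavy or a leaf. Along this walk, $\delta$ and $m$ are martingales. By Markov's inequality, we stop at a heavy node with probability at most $\delta_o/M$. If the walk takes a step, its last node has a parent that is not heavy, so $|m|\le M^2+1$ there. Martingale increments are orthogonal, so the expected sum of $s_v^2$ over the nodes that the walk leaves is at most $(M^2+1)^2\le4M^4$. Unrolling \eqref{eq:step} gives
$$\Psi(x)-\delta_o=\frac{e_o}T\le\frac{4\delta_o}M+8\zeta h+\frac{hM^{-4}}T+\frac{12M^{20}}T\le\frac{4\delta_o}M+\frac{21}{M^2}.$$
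Multiply by $M^h$, and use $M^h\delta_o=\cost(x,y_o)$ and $M^h\le Md$.
\end{proof}

\begin{lemma}\label{lem:cheap}
There are valid tables such that, for every node $v$ of height $j$, the table $V_v^t$ has a sampler of price at most $\Lambda^jM^{81t}$, where $\Lambda=O(\log^6M)$.
\end{lemma}
\begin{proof}
We use induction on $j$. If $j=0$ or $t=0$, the record of $v$ determines the table. Otherwise put $C=\Lambda^{j-1}M^{81t}$ and $P=M^{120}$. It suffices to construct $V_v^t$ with price $O(\log^6M)\,C$, where the implied constant is absolute.

Collect the tables $V_{v_b}^\tau$, for all $b$ and all $\tau<t$, into one table $\mathsf{Past}$. Running all their samplers has price at most $MT\cdot M^{-81}C=M^{-58}C$. Likewise, collect the $M$ tables $V^t_{v_b}$ into a table $\mathsf{Now}$, of price at most $MC$. These tables are anchored at $v$, with baselines $U_{v_b}$.

For a grid state $\sigma$ that has a narrow split, write $S^t=\frac1M\sum_bE_b+K$, where
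$$E_b(\sigma)=\sum_a\pi^t(a)V_{v_b}^t(a_{b-1},a_b),\qquad K(\sigma)=S^t(\sigma)-\sum_a\pi^t(a)Q^t(a).$$
At other grid states set $E_b=K=0$. Each entry of these tables involves at most $MT(3M^{29})^2\le P$ entries of the children's tables.

Two narrow splits of $\sigma$ differ by at most $4\eta M^{j-1}$ in each coordinate. By Lemma~\ref{lem:basic}, each $V^t_{v_b}(a_{b-1},a_b)$ therefore varies by at most $16\eta+2\zeta\le17\eta$ over narrow splits, and so does $Q^t(a)$. In particular, $|K|\le17\eta$, and $E_b$ is within $4$ of the value of $U_{v_b}$ at a fixed narrow split.

\emph{Dependence on $\mathsf{Past}$.} Hold $\mathsf{Now}$ fixed, and change the relevant entries of $\mathsf{Past}$ by at most $\xi$. Then $H^t$ changes by at most $T\xi$ in each coordinate. Differentiating the formula for $\pi^t$ shows that it changes by at most $2\beta T\xi$ in $\ell_1$ norm. The quantities averaged under $\pi^t$ vary by less than $1$, so their averages change by at most $2\beta T\xi$. Since $f$ is $1$-Lipschitz in the maximum norm, $S^t$ changes by at most $2T\xi$. Hence $E_b$ and $K$ change by at most $M^{29}\xi$.

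\emph{Dependence on the current round.} Hold $\mathsf{Past}$ fixed. Then $E_b$ is $1$-Lipschitz in the single table $V^t_{v_b}$. As a function of the vector $Q=Q^t$, the remainder $K$ has gradient $\pi'-\pi^t$, where $\pi'$ is the distribution proportional to $\pi^te^{-\beta Q}$. The vectors $Q$ that vary by at most $17\eta$ form a convex set, and on this set
$$\|\pi'-\pi^t\|_1\le e^{17\beta\eta}-1\le34/M.$$
So $K$ is $(34/M)$-Lipschitz in $\mathsf{Now}$.

Thus $E_b$ is $P$-local at $v$ over $(V_{v_b}^t,\mathsf{Past})$ with constants $(1,M^{29})$, and $K$ is $P$-local at $v$ over $(\mathsf{Now},\mathsf{Past})$ with constants $(34/M,M^{29})$. In both cases $\sum_iL_i^2C_i=O(C)$. Lemma~\ref{lem:compose}(b) gives tables $\widetilde E_b$ and $\widetilde K$ with error at most $1/P$ and price $O(\log^3M)\,C$. They are anchored at $v$. By Lemma~\ref{lem:compose}(a), the anchored table $\widetilde E=\frac1M\sum_b\widetilde E_b$ also has price $O(\log^3M)\,C$.

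\emph{Taking the minimum.} Define $\widehat R$ and $\widehat V$ in the same way as $R^t$ and $\overline V^t_v$, but with $\widetilde E+\widetilde K$ in place of $S^t$. Then $|\widehat V-\overline V_v^t|\le2/P$. Inequality \eqref{eq:Rlow} uses only the tables below $v$, and it gives $\widehat R\ge U_v-3$. A grid state $\sigma'$ with $\|\sigma-\sigma'\|_1>4M^j$ therefore contributes more than $U_v(\sigma)+1$ to the minimum in \eqref{eq:env}, and loses to the nearest grid state. So only $O(M^{54})$ grid states matter. For each of them, $A^t$ involves $O(M^{59})$ entries of $\mathsf{Past}$.

Hence $\widehat V$ is $P$-local at $v$ over $(\widetilde E,\widetilde K,\mathsf{Past})$ with constants $(1,1,1)$. A last application of Lemma~\ref{lem:compose}(b) gives a table $V_v^t$ of price $O(\log^6M)\,C$ with $|V_v^t-\overline V_v^t|\le3/P\le\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pack}]
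Use the tables of Lemma~\ref{lem:cheap}. Then $\Psi$ has a sampler of price $T\Lambda^hM^{81T}$. This is at most $\kappa(d)$, because
$$\Lambda^h=d^{\,O(\log\log M/\log M)},\qquad M^{81T}=2^{O((\log d)^{11/12}\log\log d)}.$$
Apply Lemma~\ref{lem:max} to $\Psi$ with $P=2|X|$ and $\xi=M^{-2}/2$. Let $q$ be four times the price of the resulting probe, so that $q\le\kappa(d)\log(2|X|)$. By two uses of Markov's inequality, on any instance the probe has probability at least $1/2$ of reading at most $q$ records and estimating every $\Psi(x)$ to within $M^{-2}$. Call this event success. On success, Lemma~\ref{lem:accurate} shows that $M^h$ times the estimate is within $\frac{22}M(\cost(x,y_o)+d)$ of $\cost(x,y_o)$, for every $x\in X$.

Fix one instance for each $y\in Y$. Some outcome of the coins succeeds on at least half of them. This outcome reads the same nodes on every instance. Suppose that two successful profiles $y,y'$ have the same records at these nodes. Then they receive the same estimates, so for every $x\in X$ the numbers $u=\cost(x,y)+d$ and $u'=\cost(x,y')+d$ satisfy $|u-u'|\le\frac{22}M(u+u')$. Their ratio is then at most $1+88/M\le1+\theta$, which forces $y=y'$. Hence $|Y|/2$ is at most the number of possible contents of $q$ records. That is,
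$$\log|Y|\le1+q\cdot O\big(M\log((|z|+2)|\Gamma|)\big).\qedhere$$
\end{proof}

\section{Full Participation Model}
Following the terminology of \cite{FFM20}, we first let every voter take part in comparing the alternatives on the ballot.

\begin{theorem}\label{thm:main}
For every fixed $\varepsilon>0$, median string, center string and sum-of-pairs multiple alignment each have a deterministic $(1+\varepsilon)$-approximation algorithm with running time
$$2^{O_\varepsilon(\kappa(\OPT)\log^2N)}\le2^{N^{o(1)}}.$$
\end{theorem}

A polynomial-time reduction composed with such an algorithm still runs in time $2^{N^{o(1)}}$. By the PCP theorem, an APX-hard problem is NP-hard to approximate within some constant above $1$. This gives the following.

\begin{corollary}
If one of the three problems is NP-hard to approximate within some constant $c>1$, then $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{N^{o(1)}})$. In particular, under ETH none of them is APX-hard.
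\end{corollary}

\subsection{The Pruned Ballot Algorithm}
Let $X$ be the set of all substrings of the inputs, including the empty string, so that $|X|\le N^2$. For a fixed integer $k$, let $\Gamma=\Gamma_k$ consist of all averages of $k$ point masses, except for the column $e_-$. Then $\Gamma_1=\Sigma$ and $|\Gamma_k|\le(N+1)^k$, and $\cost$ can be computed exactly in polynomial time.

\begin{definition}
The \textbf{Pruned Ballot} algorithm takes an input string $z$, an integer $d\ge0$ and a fixed rational $\alpha\in(0,1]$. If $d$ is below a constant $d_1(\alpha)$, it returns all of $\Ball(z,d)$. Otherwise it sets
$$\ell=\lceil\log\log d\rceil,\qquad B=\lceil d^{1/\ell}\rceil,\qquad\theta=\alpha/(4\ell),$$
and builds lists $\mathcal L_i(u)$ for all substrings $u$ of $z$, starting from $\mathcal L_0(u)=\Ball(u,1)$. For $i=1,\dots,\ell$, it runs through all factorizations $u=u_1\cdots u_B$ and all concatenations $y_1\cdots y_B$ with $y_b\in\mathcal L_{i-1}(u_b)$. It adds a concatenation to $\mathcal L_i(u)$ unless it is $(\theta,B^i)$-similar on $X$ to a profile already there. It returns $\mathcal L_\ell(z)$.
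\end{definition}

\begin{lemma}\label{lem:ballot}
For a suitable $d_1(\alpha)$, the algorithm runs in time $2^{O_{\alpha,k}(\kappa(d)\log^2N)}$. For every $y\in\Ball(z,d)$, its output contains a profile $y'$ such that
$$\cost(x_i,y')\le(1+\alpha)\cost(x_i,y)+\alpha d\qquad\text{for all }i.$$
\end{lemma}
\begin{proof}
For $d<d_1$ the ball has polynomial size, and we take $y'=y$. Since $\log B\ge(\log d)/\ell$, we can choose $d_1$ so that $d\ge d_1$ implies $B\ge d_0$, $\theta\ge88(\log B)^{-1/24}$ and $B^\ell\le2d$.

By induction, $\mathcal L_i(u)\subseteq\Ball(u,B^i)$. For $i\ge1$ no two of its members are similar, so Theorem~\ref{thm:pack} bounds its size by $W=2^{O_k(\kappa(d)\log^2N)}$. The same bound holds for $i=0$. Each list is built from at most $((N+1)W)^B$ concatenations. As $B=d^{O(1/\log\log d)}$, the time bound follows.

We show by induction that every $y\in\Ball(u,B^i)$ has a $y'\in\mathcal L_i(u)$ with
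$$\cost(x,y')+B^i\le(1+\theta)^i\big(\cost(x,y)+B^i\big)\qquad\text{for all }x\in X.$$
This is trivial for $i=0$. For $i\ge1$, cut an optimal edit script to write $u=u_1\cdots u_B$ and $y=y_1\cdots y_B$ with $\ed(u_b,y_b)\le B^{i-1}$. Let $y_b'\in\mathcal L_{i-1}(u_b)$ be given by induction. For $x\in X$, take a factorization of $x$ that is optimal for $y_1,\dots,y_B$. Its pieces lie in $X$. Summing the inductive inequalities over the pieces and using \eqref{eq:cat} gives
$$\cost(x,y_1'\cdots y_B')+B^i\le(1+\theta)^{i-1}\big(\cost(x,y)+B^i\big).$$
The list $\mathcal L_i(u)$ contains $y_1'\cdots y'_B$ or a similar profile, which loses at most one more factor $1+\theta$. This completes the induction. Finally, $(1+\theta)^\ell\le1+\alpha/2$ and $B^\ell\le2d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The known $2$-approximations give a number $r\in[\OPT,2\OPT]$ in polynomial time. We run Pruned Ballot for every input string $z$ and every $d\le2kr$, and keep the best solution found. The constants $k$ and $\alpha$ are chosen below, and the time bound follows from Lemma~\ref{lem:ballot}.

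\emph{Median and center.} Take $k=1$ and $\alpha\le\varepsilon/2$. Let $y^*$ be optimal. The input $z$ closest to $y^*$ has $d=\ed(z,y^*)\le\OPT$. The ballot for this pair $(z,d)$ contains a string $y'$ with $\ed(x_i,y')\le(1+\alpha)\ed(x_i,y^*)+\alpha\OPT$ for all $i$. Averaging or maximizing over $i$ gives value at most $(1+2\alpha)\OPT$.

\emph{Multiple alignment.} Take $k=\lceil9/\varepsilon\rceil$ and $\alpha=1/k^2$. Write $F(y)=\frac2n\sum_i\cost(x_i,y)$. Represent row $i$ of an alignment by the concatenation $\phi_i$ of the point masses of its symbols, and let $\bar\phi$ be the mean of the $\phi_i$. For every vector $w$, the cost of the alignment satisfies
\begin{equation}\label{eq:var}
\frac1{2n^2}\sum_{i,j}\|\phi_i-\phi_j\|_2^2=\frac1n\sum_i\|\phi_i-\bar\phi\|_2^2=\frac1n\sum_i\|\phi_i-w\|_2^2-\|w-\bar\phi\|_2^2.
\end{equation}

Any profile $y$ yields an alignment of cost at most $F(y)$, as follows. Match each $x_i$ optimally with $y$. Use one alignment column for each column of $y$, and one for each unmatched letter. Let $w$ agree with $y$ on columns of the first kind and equal $e_-$ on the others. Then $\frac12\|\phi_i-w\|_2^2=\cost(x_i,y)$, and \eqref{eq:var} applies. In particular, $F(y)\ge\OPT$ for every $y$. The algorithm converts each profile on its ballots in this way.

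Conversely, fix an optimal alignment, and let $w$ be the mean of $k$ independent uniformly random rows. Let $y\in\Gamma_k^*$ be $w$ with the columns equal to $e_-$ deleted. Then $\cost(x_i,y)\le\frac12\|\phi_i-w\|_2^2$ and $\EX\|w-\bar\phi\|_2^2=\OPT/k$. By \eqref{eq:var}, $\EX[F(y)]\le(1+1/k)\OPT$.

Let $z$ be the input string in the first sampled row. Then $\ed(z,y)$ is at most the number of columns in which some sampled row differs from the first, so $\EX[\ed(z,y)]\le k\,\OPT$. Hence some sample satisfies
$$\big(F(y)-\OPT\big)+\ed(z,y)/k^2\le2\,\OPT/k.$$
Both terms on the left are nonnegative, so $F(y)\le(1+2/k)\OPT$ and $d=\ed(z,y)\le2k\,\OPT$. The ballot for $(z,d)$ therefore contains a profile $y'$ with
$$F(y')\le(1+k^{-2})(1+2/k)\OPT+4\,\OPT/k\le(1+9/k)\OPT.\qedhere$$
\end{proof}

\section{Limited Participation Model}
For the median, a small random committee can act alone.

\begin{definition}
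The \textbf{Sample Median} rule with parameter $s$ draws $s$ inputs independently and uniformly at random, and returns an exact median of the sample.
\end{definition}

The rule takes time $N^{O(s)}$ by dynamic programming \cite{San75}, so the next theorem gives a second subexponential scheme.

\begin{theorem}\label{thm:sample}
For every $\varepsilon>0$ there is a constant $c_\varepsilon$ such that, if $s\ge c_\varepsilon\,\kappa(\OPT)\log^2N$, the Sample Median rule returns a $(1+\varepsilon)$-approximate median with probability at least $4/5$.
\end{theorem}
\begin{proof}
Let $y^*$ be an optimal median, so that $|y^*|\le2N$. Let $\widehat y$ be the output, and let $\widehat{SC}$ denote average distance to the sample. Put $d=\lfloor20\,\OPT\rfloor$ and $\theta=\min(1,\varepsilon/121)$. Let $Y$ be a maximal set of strings in $\Ball(y^*,d)$ of which no two are $(\theta,d)$-similar on the inputs. Then $\log|Y|=O_\varepsilon(\kappa(\OPT)\log^2N)$. This follows from Theorem~\ref{thm:pack} when $d$ is large in terms of $\theta$, and from counting the whole ball otherwise.

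By Markov's inequality, $\widehat{SC}(y^*)\le10\,\OPT$ with probability at least $9/10$. For $y\in Y$, the differences $\ed(x_i,y)-\ed(x_i,y^*)$ lie in $[-d,d]$. By Hoeffding's inequality and a union bound, with probability at least $9/10$,
$$SC(y)-SC(y^*)\le\widehat{SC}(y)-\widehat{SC}(y^*)+\theta d\qquad\text{for all }y\in Y.$$
Suppose both events occur. Then $\ed(\widehat y,y^*)\le\widehat{SC}(\widehat y)+\widehat{SC}(y^*)\le20\,\OPT$, so $\widehat y$ is similar to some $y\in Y$. It follows that
$$\widehat{SC}(y)\le\widehat{SC}(\widehat y)+\theta\big(\widehat{SC}(\widehat y)+d\big)\le\widehat{SC}(y^*)+30\,\theta\,\OPT,$$
and hence $SC(y)\le(1+50\theta)\OPT$. Using similarity once more,
$$SC(\widehat y)\le SC(y)+\theta\big(SC(y)+d\big)\le(1+121\theta)\OPT.\qedhere$$
\end{proof}

\section{Future Directions}
Our bounds are asymptotic, and the constants hidden in $O_\varepsilon$ are far too large for practical use. It would be useful to know the true order of $\kappa(d)$ in Theorem~\ref{thm:pack}, and whether the running time can be brought down to $2^{\OPT^{o(1)}}\mathrm{poly}(N)$. We have treated unit costs only. Our reduction for multiple alignment uses the fact that the mismatch cost is a squared Euclidean distance, so general metric scores would need another argument. Finally, the voters in Theorem~\ref{thm:sample} reveal their strings in full, and one can ask how much of the guarantee survives when they answer only ordinal queries.

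\end{document}
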